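\documentclass[leqno,11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1.1in]{geometry}

\newtheorem{ithm}{Theorem}
\newtheorem{icor}[ithm]{Corollary}
\newtheorem{iconj}[ithm]{Conjecture}
\newtheorem{iquestion}[ithm]{Question}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{idef}[ithm]{Definition}
\newtheorem{irem}[ithm]{Remark}
\newtheorem{definition}[thm]{Definition}
\newtheorem{construction}[thm]{Construction}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\on}{\operatorname}

\begin{document}

\title[Limits Of Robustly Non-Convex Hypersurfaces]{Every Non-Convex Hypersurface Is A Limit Of Robustly Non-Convex Ones}
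\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a closed hypersurface in a contact manifold of dimension at least five is non-convex if and only if it is a $C^r$-limit of robustly non-convex hypersurfaces, for any $1\le r<2$. This fails for $r=2$. We disprove Chaidez's conjecture that robust non-convexity is always caused by a heterodimensional cycle, and we identify the property that such cycles do detect. Far from cycles, we prove Giroux's $C^\infty$-genericity theorem under an entropy bound. The main tool is a connecting lemma for characteristic foliations.
\end{abstract}

\maketitle

\section{Introduction}

Convex hypersurfaces, meaning those transverse to some contact vector field, are the hypersurfaces along which one cuts and reglues contact manifolds. In dimension three they are useful because they are generic.

\begin{ithm}[Giroux \cite{G1}]
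Convex surfaces are $C^\infty$-dense among the closed oriented surfaces of a contact $3$-manifold.
\end{ithm}

In higher dimensions, Honda-Huang \cite{HH} proved that convex hypersurfaces are $C^0$-dense (see also Eliashberg-Pancholi \cite{EP}), and Breen \cite{Br} proved that a Morse-Smale characteristic foliation implies convexity. Smooth density, however, is false. Call a hypersurface \emph{robustly non-convex} if it has a $C^2$-neighborhood containing no convex hypersurface.

\begin{ithm}[Chaidez \cite{C}] \label{thm:chaidez}
Robustly non-convex closed hypersurfaces exist in each contact manifold of dimension at least five.
\end{ithm}

These examples are very special: they are built from geodesic flows of hyperbolic manifolds. One would like to know where robust non-convexity occurs in general, and what causes it. Chaidez proposed an answer to the second question.

\begin{iconj}[Cycles \cite{C}] \label{conj:cycles}
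Robust non-convexity is equivalent to the presence, in the characteristic foliation, of a robust heterodimensional cycle through a positive and a negative hyperbolic orbit.
\end{iconj}

Our main result answers the first question in every topology from $C^1$ up to, but not including, $C^2$. For $1<r<2$ we write $C^r$ for the H\"older class $C^{1,r-1}$. All hypersurfaces are smooth.

\begin{ithm}[Main Theorem] \label{thm:main}
Let $\Sigma$ be a closed cooriented hypersurface in a contact manifold of dimension at least five, and let $1\le r<2$. The following are equivalent.
\begin{enumerate}[label=(\alph*)]
\item $\Sigma$ is not convex.
\item $\Sigma$ is a $C^r$-limit of robustly non-convex hypersurfaces.
\item $\Sigma$ is a $C^r$-limit of hypersurfaces with a robust retrograde connection (Definition \ref{def:signs}).
\end{enumerate}
\end{ithm}

\noindent Thus Giroux's theorem holds on a $C^r$-open set of hypersurfaces only when every member of that set is already convex. Nothing is assumed about the topology, the singularities or the dynamics of $\Sigma$, and the bound $r<2$ is optimal (Remark \ref{rmk:optimal}). As a consequence, we will see that Conjecture \ref{conj:cycles} is false.

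\subsection{Characteristic Foliations}
From now on $(Y,\xi)$ is a cooriented contact manifold of dimension $2n+1\ge 5$, and hypersurfaces are closed, cooriented and (without loss of generality) connected. Choose a contact form $\alpha$ with Reeb field $R$ and a defining function $F$ for $\Sigma$. Define a vector field $Z$ and a function $a$ near $\Sigma$ by
\begin{equation} \label{eq:Z}
a=dF(R),\qquad \alpha(Z)=0,\qquad \iota_Zd\alpha=a\,\alpha-dF.
\end{equation}
Then $Z$ is tangent to the levels of $F$ and directs their characteristic foliations. Its zeros are the \emph{singular} points, and $a\neq0$ there. All other points are \emph{regular}. The flow $\phi$ of $Z$ on $\Sigma$ rescales the form $\beta=\alpha|_\Sigma$ by the rule
\[
\phi_t^*\beta=e^{A(\cdot,t)}\beta\qquad\text{where}\qquad A(p,t)=\int_0^t a(\phi_sp)\,ds .
\]
We call the integral of $a$ along an orbit segment its \emph{gain}.

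\begin{idef}[Signs And Connections] \label{def:signs}
A compact invariant set is \emph{positive} if $\int a\,d\m>0$ for every invariant probability measure $\m$ on it, and \emph{negative} if these integrals are all negative. A closed orbit is \emph{neutral} if its gain is zero.

A \emph{retrograde connection} is an orbit from a negative hyperbolic basic set to a positive one. If there is also an orbit in the opposite direction, the two sets form a \emph{positive-negative cycle}. Either configuration is \emph{robust} if it is present for the continuations of the two sets in every $C^2$-close hypersurface.
\end{idef}

Neutral closed orbits and retrograde connections are the analogues of the two obstructions to convexity found by Giroux for surfaces \cite{G2}.

\subsection{Cycles}
Positive-negative cycles turn out to detect the failure of a property that is strictly weaker than convexity.

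\begin{idef}[Split]
A hypersurface is \emph{split} if each chain recurrence class of its characteristic flow is positive or negative. Equivalently, some Reeb field is transverse to $\Sigma$ along the chain recurrent set (Lemma \ref{lem:split}).
\end{idef}

\begin{ithm}[Cycles] \label{thm:cycles}
Suppose that the singular points of $\Sigma$ are hyperbolic, and let $1\le r<2$. Then $\Sigma$ is a $C^r$-limit of hypersurfaces with a robust positive-negative heterodimensional cycle if and only if $\Sigma$ is not split.
\end{ithm}

\noindent The hypothesis on singular points is $C^\infty$-generic. The gap between convex and split hypersurfaces produces counterexamples to Conjecture \ref{conj:cycles} everywhere.

\begin{ithm}[Counterexamples] \label{thm:counter}
Every hypersurface is a $C^0$-limit of robustly non-convex split hypersurfaces. Each of these has a $C^1$-neighborhood in which no chain recurrence class contains both a positive and a negative orbit. In particular, Conjecture \ref{conj:cycles} is false in every contact manifold of dimension at least five.
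\end{ithm}

This reproves Theorem \ref{thm:chaidez} and includes the $C^0$-density of robustly non-convex hypersurfaces, which was also conjectured in \cite{C}. That density statement is the subject of work of Chaidez-Huang \cite{CH}, announced in \cite{C}, which proceeds by creating robust cycles. We claim no priority for it.

\subsection{Entropy}
For split hypersurfaces, a part of Giroux's theorem survives in the $C^\infty$-topology. Let $\cR_+$ and $\cR_-$ be the unions of the positive and of the negative classes, and choose $\alpha$ with $\pm a>0$ on $\cR_\pm$. Near these sets $\beta$ is a Liouville form with Liouville field $Z/a$. Let $h_\pm(\Sigma)$ be the topological entropy of the Liouville flow on $\cR_\pm$. By Abramov's formula it does not depend on $\alpha$.

\begin{ithm}[Smooth Genericity, Theorem \ref{thm:dimension}] \label{thm:entropy}
Let $\Sigma=F^{-1}(0)$ be split, with $h_+(\Sigma)+h_-(\Sigma)<1$. Then $F^{-1}(\tau)$ is convex for almost every small $\tau$.
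\end{ithm}

\noindent Together with Theorem \ref{thm:cycles}, this gives a replacement for Conjecture \ref{conj:cycles}.

\begin{icor}
A robustly non-convex hypersurface with hyperbolic singular points has exactly one of the following properties: it is a $C^r$-limit of hypersurfaces with robust positive-negative cycles for every $r<2$, or it is split and $h_++h_-\ge1$.
\end{icor}

\begin{irem}[Optimality] \label{rmk:optimal}
Let the characteristic foliation of $\Sigma$ be gradient-like with hyperbolic zeros, and suppose that it has an orbit from a negative zero to a positive one. Such hypersurfaces occur in the course of a bypass attachment \cite{HH}, and they are not convex. Any $C^2$-close hypersurface has finite chain recurrent set, so it is a smooth limit of convex hypersurfaces by Theorem \ref{thm:entropy}. Hence Theorem \ref{thm:main} fails for $r=2$.
\end{irem}

\subsection{Connecting Lemma And Blenders}
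The main step is to turn an arbitrary failure of convexity into one of Giroux's two obstructions.

\begin{ithm}[Propositions \ref{prop:neutral} and \ref{prop:retro}] \label{thm:connect}
Let $r<2$.
\begin{enumerate}[label=(\alph*)]
\item A non-convex hypersurface is a $C^r$-limit of hypersurfaces with a neutral closed orbit or a linear retrograde connection (Definition \ref{def:linear}).
\item A non-split hypersurface with hyperbolic singular points is a $C^r$-limit of hypersurfaces with a neutral closed orbit.
\end{enumerate}
\end{ithm}

The closing and connecting lemmas of smooth dynamics \cite{PR,Ha,BC} rely on perturbations supported in a ball of radius $\rho$ that move its center by a fixed fraction of $\rho$, in any direction. We have no such perturbations once $r>1$. A contact Hamiltonian of $C^r$-norm $\epsilon$ supported in that ball moves the center by only about $\epsilon\rho^r$ transversely to the contact planes. To close a gap we must therefore use a much larger ball, which the orbit may visit an uncontrolled number of times.

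We show that the number of visits does not matter. Any finite set of points can be carried to prescribed nearby positions by a $C^r$-small contact Hamiltonian, with a bound independent of the number of points and of their spacing (Proposition \ref{prop:transport}). This is a contact and H\"older version of a $C^0$ lemma of Nitecki-Shub \cite{NS}. Its proof gathers the points into clusters one dyadic scale at a time, in the spirit of the self-similar incompressible flows that go back to Aizenman \cite{Ai}.

The second step makes the obstructions robust.

\begin{ithm}[Propositions \ref{prop:stab_retro} and \ref{prop:stab_neutral}] \label{thm:stabilize}
Let $r<2$. An arbitrarily $C^r$-small perturbation turns a linear retrograde connection into a robust retrograde connection, and a neutral closed orbit into a robust positive-negative heterodimensional cycle.
\end{ithm}

Here we use the blenders of Bonatti-D\'iaz \cite{BD}. They were brought into contact dynamics by Chaidez \cite{C}, and have since been applied by Gong-Hu \cite{GH}. Since $r<2$, we can install an exactly affine blender, modelled on those of \cite[\S6.2]{BDV}, and its properties can be checked directly.

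\subsection{Non-Convex Hypersurfaces}
We now deduce Theorems \ref{thm:main}, \ref{thm:cycles} and \ref{thm:counter}, using some elementary results from Section \ref{sec:flows}.

\begin{proof}[Proof of Theorem \ref{thm:main}]
A robust positive-negative cycle contains a robust retrograde connection, so (a) implies (c) by Theorems \ref{thm:connect}(a) and \ref{thm:stabilize}. Corollary \ref{cor:obstruction} shows that (c) implies (b). Finally, (b) implies (a) because transversality to a fixed vector field is a $C^1$-open condition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cycles}]
If $\Sigma$ is not split, apply Theorems \ref{thm:connect}(b) and \ref{thm:stabilize}. If $\Sigma$ is split, so is every $C^1$-close hypersurface (Lemma \ref{lem:split}). A cycle lies in a single chain recurrence class, so none of these has a positive-negative cycle.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:counter}]
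By \cite{HH} and Lemma \ref{lem:example}, every hypersurface is a $C^0$-limit of hypersurfaces that are split and not convex. By Theorem \ref{thm:main}, these are $C^1$-limits of robustly non-convex hypersurfaces. The theorem follows because splitness is $C^1$-open.
\end{proof}

\subsection{Questions}
Our approximations are made below $C^2$, while robustness refers to $C^2$. By Remark \ref{rmk:optimal} this is unavoidable in Theorem \ref{thm:main}. The following statement could still hold, and we do not prove it.

\begin{iquestion}
Is every robustly non-convex hypersurface a $C^2$-limit of hypersurfaces with robust retrograde connections?
\end{iquestion}

\noindent We also leave open whether the constant $1$ in Theorem \ref{thm:entropy} is optimal.

\subsection*{Outline}
Section \ref{sec:flows} contains a convexity criterion and the local models. Section \ref{sec:transport} proves the transport result, and Section \ref{sec:connecting} uses it to prove Theorem \ref{thm:connect}. Theorems \ref{thm:stabilize} and \ref{thm:entropy} are proved in Sections \ref{sec:blenders} and \ref{sec:entropy}. We fix $r\in(1,2)$ throughout, and a \emph{small perturbation} means one that can be made arbitrarily small in $C^r$.

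\section{Characteristic Flows} \label{sec:flows}

In this section we express convexity and splitness through the function $A$, and we describe the charts in which perturbations will be made.

\subsection{Convexity Criterion}
Multiplying $F$ by a positive function multiplies $Z$ and $a$ along $\Sigma$ by that function, and does not change gains. Multiplying both $\alpha$ and $F$ by $e^u$ preserves $Z|_\Sigma$ and replaces $a$ by $a+Zu$. So Definition \ref{def:signs} is independent of choices. Reversing the coorientation of $\Sigma$ reverses time and exchanges positive and negative sets. Note also that
\begin{equation} \label{eq:average}
\frac1T A(\cdot,T)=a+Zu\qquad\text{for}\qquad u=\frac1T\int_0^TA(\cdot,t)\,dt .
\end{equation}
On a positive (or negative) compact invariant set, the left side is positive (or negative) for all large $T$.

Call the orbit of $p$ \emph{obstructing} if $A(p,\cdot)$ is bounded below on $\R$. The next criterion is a rank one case of a classical principle for linear cocycles without bounded solutions \cite{SS,Se}. We claim no novelty for it (cf. also \cite{C2}).

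\begin{prop}[Criterion] \label{prop:criterion}
A hypersurface is convex if and only if it has no obstructing orbit.
\end{prop}

\begin{proof}
The contact vector field $X_u$ with Hamiltonian $u$ satisfies $\alpha(X_u)=u$ and $\iota_{X_u}d\alpha=du(R)\alpha-du$. By (\ref{eq:Z}) we get $dF(X_u)=au-Zu$. So $\Sigma$ is convex exactly when
\begin{equation} \label{eq:convex}
au-Zu>0\qquad\text{for some smooth }u:\Sigma\to\R .
\end{equation}
Suppose that $au-Zu\ge c>0$. The function $w(t)=e^{-A(p,t)}u(\phi_tp)$ satisfies $w'\le-ce^{-A(p,t)}$. If the orbit of $p$ were obstructing, $w$ would be bounded, so $e^{-A(p,\cdot)}$ would be integrable. Then $w$ would tend to $0$ along sequences going to both $+\infty$ and $-\infty$. This is impossible for a strictly decreasing function.

Conversely, suppose that no orbit is obstructing. By compactness there is a $T_0$ such that every $p$ has $A(p,t)<-1$ for some $|t|\le T_0$. By the cocycle identity, every $p$ has $A(p,t)<-k$ for some $|t|\le kT_0$. Since $a$ is bounded, the average of $e^{-A(p,\cdot)}$ over $[-T,T]$ tends to infinity with $T$, uniformly in $p$. Put
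\[
u(p)=\int_{-T}^T\Big(\frac t{2T}-\frac{\on{sign}t}{2}\Big)e^{-A(p,t)}\,dt .
\]
Differentiating $e^{-A(p,s)}u(\phi_sp)$ at $s=0$ gives $au-Zu=\frac1{2T}\int_{-T}^Te^{-A}dt-1$. This is positive for large $T$.
\end{proof}

\begin{cor} \label{cor:obstruction}
A hypersurface with an orbit from a negative set to a positive set is not convex. A hypersurface with a robust retrograde connection is robustly non-convex.
\end{cor}

\begin{proof}
By (\ref{eq:average}) we may assume that $a<0$ near the first set and $a>0$ near the second. Then $A\to+\infty$ at both ends of the orbit. These signs persist under perturbation.
\end{proof}

\begin{lemma}[Split Hypersurfaces] \label{lem:split}
A hypersurface is split if and only if, for some contact form, $a$ does not vanish on the chain recurrent set $\cR$. Splitness is $C^1$-open.
\end{lemma}

\begin{proof}
Chain recurrence classes are connected, so the condition is sufficient. Suppose that $\Sigma$ is split. A Hausdorff limit of positive classes lies in a single class and carries an invariant probability measure with $\int a\,d\m\ge0$, so this class is positive. Thus $\cR_+$ is compact, and likewise $\cR_-$. Each ergodic measure lives on one class, so $\cR_+$ is positive and $\cR_-$ is negative. Now apply (\ref{eq:average}). For openness, note that $Z$ and $a$ depend continuously on the $1$-jet of the hypersurface, and that $\cR$ is upper semicontinuous under uniformly small perturbations of $Z$.
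\end{proof}

\subsection{Boxes}
Put $m=n-1\ge1$. Let $V=\R^{2m+1}$ have coordinates $v=(w,z)$, where $w=(x,y)\in\R^m\times\R^m$, and contact form $\alpha_0=dz-y\cdot dx$. Write $B_\rho\subset V$ for the closed ball of radius $\rho$ about $0$. The contact vector field $X_H$ of a function $H$ is given by
\begin{equation} \label{eq:hamilton}
\dot x=-H_y,\qquad \dot y=H_x+yH_z,\qquad \dot z=H-y\cdot H_y .
\end{equation}
If $h^*\alpha_0=f\alpha_0$, we call $f$ the \emph{conformal factor} of $h$. We will use the contactomorphisms
\[
\Delta_\rho(x,y,z)=(\rho x,\rho y,\rho^2z)\qquad\text{and}\qquad L_{\mu,\lambda}(x,y,z)=(\mu x,\lambda\mu^{-1}y,\lambda z).
\]
They commute, and $L_{\mu,\lambda}$ has conformal factor $\lambda$. Affine functions of $w$ generate the \emph{Heisenberg translations}, which are affine, preserve $\alpha_0$ and act transitively.

\begin{definition}[Box]
A \emph{box} is a contact embedding into $Y$ of a neighborhood of
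\[
0\times[0,1]\times B_6\ \subset\ \big(\R_s\times\R_t\times V,\ \ker(\alpha_0-s\,dt)\big)
\]
under which $\Sigma$ has the defining function $-s$. Its \emph{entrance} and \emph{exit} are the copies of $B_6$ at $t=0$ and $t=1$. Its \emph{gate} and \emph{center} are the ball $B_1$ and the origin in the entrance.
\end{definition}

Any Darboux chart on a local transversal to $Z$ becomes, after a dilation, the entrance of an arbitrarily thin box. Indeed, $\phi$ preserves $\ker\beta$, the conformal class of $\beta$ determines the contact germ \cite{HH,CN}, and the model admits rescalings of $v$ and $t$. When we work with disjoint boxes, we take $\alpha$ and $F$ to agree with the model on each.

Let $H(t,v)$ be small and supported in the interior of $[0,1]\times B_6$. The characteristic foliation of the graph $\{s=H\}$ is directed by $\partial_t+X_{H_t}$. Its holonomy from entrance to exit is the time one map $h$ of $H$, and the gain of a passage through the box is the logarithm of the conformal factor of $h$. We refer to this perturbation of $\Sigma$ as \emph{inserting} $h$.

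\subsection{Traps}
The substitution $(s,z)\mapsto(-e^{-t}\zeta,\ z+e^{-t}\zeta)$ identifies the model above with
\begin{equation} \label{eq:liouville}
\big(\R_\zeta\times\R_t\times V,\ \ker(d\zeta+e^t\alpha_0)\big)\qquad\text{where}\qquad\Sigma=\{\zeta=0\}.
\end{equation}
On a graph $\{\zeta=G\}$ we have $a=1$, and $Z$ is the Liouville field of $e^t\alpha_0+dG$.

\begin{construction}[Trap] \label{con:trap}
The plane $\Pi=\{y=z=0\}\subset\R_t\times V$ is Lagrangian for $\omega=d(e^t\alpha_0)$ and has dimension $n\ge2$. Fix any open ball centered on the $t$-axis. Choose a vector field $X$ on $\Pi$, supported in this ball, such that the orbit of $\partial_t+X$ entering along the $t$-axis converges to a closed orbit. The form $\iota_X\omega$ annihilates $T\Pi$. It therefore equals $dG$ along $\Pi$ for a $C^0$-small function $G$ that vanishes on $\Pi$ and is supported in the ball. On the graph of $G$, the characteristic field is $\partial_t+X$ along $\Pi$. We call this perturbation a \emph{trap}. It makes the incoming $t$-axis converge to a positive closed orbit.
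\end{construction}

\begin{lemma} \label{lem:example}
A convex hypersurface is split, and it is a $C^0$-limit of split hypersurfaces that are not convex.
\end{lemma}

\begin{proof}
Take $u$ as in (\ref{eq:convex}). Then $Zu<0$ on the dividing set $\Gamma=\{u=0\}$, and $a-Z\log|u|$ has the sign of $u$ elsewhere. So the classes avoid $\Gamma$ and $\Sigma$ is split. The set $\Gamma$ is non-empty, since otherwise $d(\beta/u)$ would be an exact symplectic form on $\Sigma$.

Choose a collar $\Gamma\times[-1,1]$ whose fibers are orbit segments. On one fiber, place a trap in a box inside $\Gamma\times(0,1)$, and a trap for the reversed coorientation in a box inside $\Gamma\times(-1,0)$. The levels $\Gamma\times\{-1,0,1\}$ remain transverse to the flow. They cut the hypersurface into four regions that are crossed in order, so each class lies in one region. Classes in the outer regions are positive or negative as before. An invariant set in either middle region stays in the corresponding box, so it is positive or negative as well. Hence the new hypersurface is split. The orbit between the traps runs from a negative closed orbit to a positive one, so Corollary \ref{cor:obstruction} applies.
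\end{proof}

\section{Transport Of Finite Sets} \label{sec:transport}

This section contains the perturbation results on which the paper rests. Constants $C$ depend only on $m$ and $r$. We write $\|\cdot\|$ for the $C^r$-norm and put $\nu=(2-r)/3>0$.

\subsection{Words And Cost}
A \emph{word} is a finite sequence $(H_1,\dots,H_k)$ of smooth functions on $V$. Its \emph{product} is the composition of their time one maps, in this order, and its \emph{cost} is $\sum_j\|H_j\|^{1/3}$. Cost is additive under concatenation, and the inverse of the product is the product of a word of equal cost. In a fixed bounded region, a word of cost $c\le1$ moves points by $O(c)$.

We use two elementary estimates. A sum of functions with disjoint supports has norm at most $C$ times the largest of their norms. Moreover,
\begin{equation} \label{eq:scaling}
\|\rho^2H(\cdot/\rho)\|^{1/3}\le\rho^\nu\|H\|^{1/3}\qquad\text{for }0<\rho\le1 .
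\end{equation}

\begin{lemma}[Insertion] \label{lem:insertion}
The product of a word of cost $c$ supported in $\on{int}B_6$ is generated by a Hamiltonian $H(t,v)$, supported in the interior of $[0,1]\times B_6$, with $\|H\|\le Cc^3$.
\end{lemma}

\begin{proof}
Divide $[0,1]$ into intervals $[t_j,t_j+\theta_j]$ with $\theta_j=\|H_j\|^{1/3}/c$. Fix a bump function $b$ in $(0,1)$ with integral one. On the $j$-th interval put $H=\theta_j^{-1}b((t-t_j)/\theta_j)H_j(v)$. This piece has norm at most $C\theta_j^{-3}\|H_j\|=Cc^3$, and the pieces have disjoint supports.
\end{proof}

\subsection{Hamiltonian Transport}
Call a word \emph{horizontal} if it consists of compactly supported functions of $w\in\R^{2m}$ alone. Its product preserves $\alpha_0$, commutes with translation in $z$, and covers a Hamiltonian diffeomorphism of $\R^{2m}$.

\begin{lemma}[Hamiltonian Transport] \label{lem:planar}
Let $p$ and $p'$ be two $N$-tuples of distinct points of $\R^{2m}$, with $|p_i-p'_i|\le\rho\le1$ for all $i$. Then some horizontal word of cost at most $C\rho^\nu$ takes each $p_i$ to $p_i'$. The constant $C$ does not depend on $N$.
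\end{lemma}

\begin{proof}
Let $D(p,p')$ be the infimum of the costs of the horizontal words taking $p$ to $p'$. Local translations show that $D(p,p')\to0$ as $p'\to p$. The space of tuples of distinct points is connected because $2m\ge2$, so $D$ is a finite pseudo-metric on it.

We extend $D$ to tuples with repetitions. Fix a tuple $q$ of distinct points with $|q_i|\le1/10$, and put
\[
D^*(c,c')=\limsup_{\eta\to0}D(c+\eta q,\ c'+\eta q),
\]
where $\eta$ runs through the powers of $1/2$. Then $D^*$ satisfies the triangle inequality, and it agrees with $D$ on tuples of distinct points.

\vspace{3pt}
\noindent\textbf{Step 1: Lattice Moves.} Let $\ell\le1$ be a power of $1/2$, let $c$ take values in $\ell\Z^{2m}$, let $S$ be a set of indices, and let $\pm e$ be a standard basis vector. For $0\le\theta\le\ell$, obtain $c(\theta)$ from $c$ by adding $\theta e$ to the entries indexed by $S$. We claim that
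\begin{equation} \label{eq:lattice}
D^*(c(0),c(\ell))\le C\ell^\nu .
\end{equation}

Fix a function $H_e$, supported within distance $1/2$ of the segment $[e,2e]$, whose time one map is translation by $e$ on the ball of radius $1/10$ about $e$. For $\eta\le\theta\le\ell/4$, consider
\[
\sum_o\theta^2H_e\Big(\frac{w-o}{\theta}\Big),\qquad\text{where $o$ runs over the set }\{c_i:i\in S\}.
\]
The summands have disjoint supports, and they vanish within distance $\eta/10$ of the lattice. So this single function takes $c(\theta)+\eta q$ to $c(2\theta)+\eta q$. By (\ref{eq:scaling}) it costs at most $C\theta^\nu$. Summing over dyadic $\theta$, we pass from $c(\eta)+\eta q$ to $c(\ell/2)+\eta q$ at cost $C\ell^\nu$. By symmetry we continue to $c(\ell-\eta)+\eta q$ at the same cost.

It remains to pass from $c(0)+\eta q$ to $c(\eta)+\eta q$, and to do likewise at the other end. Near a lattice point $o$, this is the $\eta$-rescaling of a problem that does not involve $\eta$: among the distinct points $q_i$ with $c_i=o$, translate by $e$ those with $i\in S$ and fix the others. Solve each of these finitely many problems by a fixed word and rescale. For small $\eta$ the supports at different lattice points are disjoint, and the total cost is $O(\eta^\nu)$. The implied constant depends on $N$, but the term disappears as $\eta\to0$. This proves (\ref{eq:lattice}).

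\vspace{3pt}
\noindent\textbf{Step 2: Rounding.} Let $p^j$ be a rounding of $p$ to the lattice $2^{-j}\Z^{2m}$. The tuples $p^j$ and $p^{j+1}$ differ by a number of lattice moves of step $2^{-j-1}$ that is bounded in terms of $m$. Hence $D^*(p^j,p^{j+1})\le C2^{-j\nu}$. For large $j$ the entries of $p^j$ are distinct and converge to those of $p$, so $D^*(p^j,p)\to0$. It follows that $D^*(p^j,p)\le C2^{-j\nu}$ for all $j\ge0$, and the same holds for $p'$. Choose $j$ with $2^{-j-1}<\rho\le2^{-j}$. Then $p^j$ and $p'^j$ also differ by boundedly many lattice moves of step $2^{-j}$, so $D(p,p')\le C\rho^\nu$.
\end{proof}

\subsection{Contact Transport}
We next gain control of the $z$-coordinate and of the conformal factor.

\begin{prop}[Contact Transport] \label{prop:transport}
For each $\epsilon>0$ there is a $\delta>0$ with the following property. Let $p$ and $p'$ be two $N$-tuples of distinct points of $B_2$ with $|p_i-p_i'|<\delta$, for any $N$. Let $P\subset V$ be a finite set containing none of these points, and let $|g|<\delta$. Then there is a word of cost less than $\epsilon$, supported in $\on{int}B_6$, whose product
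\begin{enumerate}[label=(\alph*)]
\item takes $p_i$ to $p_i'$ with conformal factor $e^g$ at $p_i$, for every $i$, and
\item is the identity near $P$.
\end{enumerate}
\end{prop}

\begin{proof}
Write $\bar v\in\R^{2m}$ for the projection of $v\in V$. We use three devices.

First, by cutting off an affine function of $w$, we can move one point to any nearby position with conformal factor one, while fixing a neighborhood of finitely many other points. The cost tends to zero with the displacement. So we may put the points $p_i$ and $p'_i$ in general position at any stage, and it is enough to reach $p'$ with arbitrary accuracy at a controlled cost.

Second, let $\chi$ be a cutoff equal to $1$ on $B_3$ and supported in $B_4$. Let $\psi$ be the product of a horizontal word of small cost $c$, and let $k$ be the time one map of $\chi K$ for some function $K$. Multiply the word for $\psi$ by a cutoff equal to $1$ on $B_5$ and supported in $\on{int}B_6$. This does not change $\psi^{-1}$ on $B_4$, so it does not change the conjugate $\psi^{-1}k\psi$. Therefore
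\[
\psi^{-1}k\psi\quad\text{is the product of a word supported in $\on{int}B_6$ of cost at most}\quad Cc+\|\chi K\|^{1/3}.
\]
It is the identity near $P$ whenever $K$ vanishes near $\psi(P)$. Each step below consists of maps of this form.

Third, fix a $1$-periodic function $\kappa$ equal to $1$ near $0$ and to $0$ near $1/2$, and put $\kappa_\rho(w)=\kappa(x_1/\rho)$. Given a finite subset of $\R^{2m}$, Lemma \ref{lem:planar} provides a map $\psi$ of cost $C\rho^\nu$ that takes any chosen part of it into the interior of $\{\kappa_\rho=1\}$ and the rest into the interior of $\{\kappa_\rho=0\}$. We say that $\psi$ \emph{selects} the chosen part.

In what follows, $p_i$ denotes the current position of the $i$-th point. We keep the $\bar p_i$ distinct and outside $\bar P$.

\vspace{3pt}
\noindent\textbf{Step 1: Conformal Factor.} Take $\rho=\delta^{1/4}$, let $\psi$ select the points $\bar p_i$ from their union with $\bar P$, and put $K=gz\kappa_\rho$. Near $\psi(p_i)$ the map $k$ is $(x,e^gy,e^gz)$. So $\psi^{-1}k\psi$ has conformal factor $e^g$ at each $p_i$. Its cost is at most $C\rho^\nu+C(\delta\rho^{-2})^{1/3}$, which tends to $0$ with $\delta$. The remaining steps have conformal factor one at these points.

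\vspace{3pt}
\noindent\textbf{Step 2: Horizontal Position.} Arrange that the $2N$ points $\bar p_i,\bar p'_i$ are distinct and outside $\bar P$, and put $\rho=\max|p_i-p'_i|$. For a very short non-zero vector $e\in\R^{2m}$, Lemma \ref{lem:planar} gives a map $\psi$ that fixes $\bar P$ and each $\bar p_i$, and takes $\bar p_i'$ to $\bar p_i+e$. Its cost is at most $C\rho^\nu$, independently of $e$. Let $K(w)$ generate translation by $e$ near each $\bar p_i$, and cut it off in fixed disjoint balls that miss $\bar P$. Then $\|\chi K\|\to0$ as $e\to0$, and $\psi^{-1}k\psi(p_i)$ projects to $\bar p_i'$.

\vspace{3pt}
\noindent\textbf{Step 3: Height.} Now $p_i'-p_i$ is vertical, with $z$-component $d_i$. Choose $\rho$ with $\max|d_i|=2\rho^2$. Let $\psi$ select the points with $d_i>\rho^2$ from the union of all the $\bar p_i$ and $\bar P$, and put $K=\rho^2\kappa_\rho$. Since $\psi$ commutes with vertical translations, $\psi^{-1}k\psi$ raises the selected points by exactly $\rho^2$ and fixes the others. Lower the points with $d_i<-\rho^2$ in the same way. At cost $C\rho^\nu$, we have achieved $\max|d_i|\le\rho^2$. Repeating this with $\rho/\sqrt2,\rho/2,\dots$ makes the errors arbitrarily small at total cost $C\rho^\nu$.

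\vspace{3pt}
The value of $\rho$ in each of the last two steps is controlled by $\delta$ and the cost of the earlier steps. So the total cost tends to zero with $\delta$. In particular, for small $\delta$ the points stay in $B_3$, where $\chi=1$.
\end{proof}

\subsection{Germs And Funnels}
We need two more local perturbations. Let $e_1\in V$ be the unit vector in the $x_1$-direction, and call the ray $\R_{>0}e_1$ the \emph{axis}.

\begin{lemma}[Germs] \label{lem:germ}
Let $h$ be a germ of contactomorphism of $(V,0)$ with conformal factor one at $0$. Then a map with germ $h$ and arbitrarily small support can be inserted by a small perturbation.
\end{lemma}

\begin{proof}
The $z$-component of $h$ has no term linear in $w$, so the family $\Delta_c^{-1}h\Delta_c$ extends smoothly to $c=0$. The limit is the $\alpha_0$-preserving lift of a linear symplectic map. Since $\on{Sp}(2m)$ is connected, $h$ is joined to the identity by a smooth path of germs fixing $0$ with conformal factor one there. We take the path stationary near its ends. Its Hamiltonian satisfies $H_t(0)=0$ and $dH_t(0)=0$. Cutting $H$ off in $B_\rho$ gives a function of norm $O(\rho^{2-r})$ that generates the same germ.
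\end{proof}

\begin{lemma}[Funnels] \label{lem:funnel}
For $0<\eta\le1$ and $J\ge1$ there is a word of cost at most $C\eta^\nu$, supported in $B_{3\eta}$, whose product $\Phi_{\eta,J}$ equals $L_{2^{-J},1}$ near the segment $[0,\eta e_1]$. It preserves the axis and moves no point of the axis away from $0$.
\end{lemma}

\begin{proof}
Let $\chi\ge0$ equal $1$ on $B_2$ and be supported in $B_3$. Use the functions $(\log2)\,\chi(2^jv/\eta)\,x\cdot y$ for $j=0,\dots,J-1$. The claims follow from (\ref{eq:hamilton}) and (\ref{eq:scaling}).
\end{proof}

\section{Connecting Characteristics} \label{sec:connecting}

In this section we prove Theorem \ref{thm:connect}.

\subsection{Chains}
Fix finitely many disjoint boxes. An \emph{arc} is an orbit segment of positive length with both endpoints on gates. A \emph{$\delta$-chain} is a finite sequence of arcs, each starting on the gate where its predecessor ends, at distance less than $\delta$ from that endpoint. The chain is \emph{closed} if the first arc follows the last in the same way. Its \emph{gain} is the sum of the gains of its arcs.

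Any finite family of chains can be put in \emph{general position} as follows. First cut each arc wherever it meets a gate. The interiors of the arcs then meet the entrances at finitely many points, all outside the closed gates. Next move each arc slightly, keeping its endpoints in the balls $B_2$ of the entrances, so that the initial points are pairwise distinct and so are the terminal points. The set $P$ of interior crossings stays at a definite distance from the gates, so it contains no endpoint.

We can now apply Proposition \ref{prop:transport} in each box, sending each terminal point to the initial point of the next arc and fixing $P$. Inserting the resulting maps turns each chain into a true orbit segment.

\begin{lemma}[Neutral Closing] \label{lem:closing}
Given the boxes and a $C^r$-neighborhood $\mathcal U$ of $\Sigma$, there is a $\delta>0$ with the following property. If some closed $\delta$-chain with $N$ arcs has gain $G$ with $|G|<\delta N$, then a hypersurface in $\mathcal U$ has a neutral closed orbit.
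\end{lemma}

\begin{proof}
Put the chain in general position. This does not decrease $N$, and it changes $G$ arbitrarily little. Apply Proposition \ref{prop:transport} with $g=-G/N$, followed by Lemma \ref{lem:insertion}.
\end{proof}

\subsection{Neutral Orbits}

\begin{prop}[Theorem \ref{thm:connect}(b)] \label{prop:neutral}
If $\Sigma$ is not split and its singular points are hyperbolic, then a small perturbation creates a neutral closed orbit.
\end{prop}

\begin{proof}
Let $K$ be a class that is neither positive nor negative. Suppose first that $K$ carries an ergodic measure with $\int a\,d\m=0$. This measure is not concentrated at a singular point, so we can center a box at a point of its support. In time $T$, a typical orbit crosses the gate at least $cT$ times, for some $c>0$, and has gain $o(T)$. It also returns infinitely often to each neighborhood of the center. So Lemma \ref{lem:closing} applies for every $\delta$.

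Otherwise, $K$ carries ergodic measures $\m_\pm$ with $\pm\int a\,d\m_\pm>0$. In particular it contains a regular point $o$. Let $U$ be an open neighborhood of the singular points in which sufficiently fine pseudo-orbits are shadowed by true orbits \cite[\S18.1]{KH}.

We choose disjoint boxes, one centered at $o$, so that the orbit of each point of $\Sigma\setminus U$ meets the \emph{half gate} $\on{int}B_{1/2}$ of some box within a bounded time. To do so, cover $\Sigma\setminus U$ by finitely many compact flow boxes and treat them in turn. Each flow line in the current flow box contains a point off the entrances chosen so far, and we place a small new entrance there, in a time slice. Finitely many of the new half gates meet all of these flow lines, and we may move the corresponding entrances to distinct time slices. At the end, thicken the entrances slightly.

Fix $\delta>0$. Consider a very fine pseudo-orbit from $o$ to $o$, of duration $T\ge1$. Cut it at times when it is very near a half gate, so that each piece has duration at least $1$ and lies in $U$ apart from initial and final parts of bounded duration. By shadowing in $U$ and continuity of the flow, each piece is uniformly close to an arc. We obtain a closed $\delta$-chain that begins and ends within $\delta/2$ of $o$. Its gain differs from the integral of $a$ along the pseudo-orbit by at most $\epsilon'T$, where $\epsilon'$ tends to zero with the size of the jumps, independently of $T$.

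Apply this to a pseudo-orbit that goes from $o$ to an $\m_\pm$-typical point, follows the orbit of that point for a very long time, and returns to $o$. We get two closed $\delta$-chains with gains $G_+>0>G_-$, which can be concatenated in any order. Concatenate many copies, each time choosing the sign opposite to that of the running total. The gain stays bounded while the number of arcs grows, so Lemma \ref{lem:closing} applies.
\end{proof}

\subsection{Retrograde Connections}
Theorem \ref{thm:connect}(a) makes no assumption on singular points. The next lemma handles orbits that converge to them.

\begin{lemma}[Singular Ends] \label{lem:singular}
Let $p$ be a regular point whose limit set $\omega(p)$ consists of singular points with $a>0$. Then a small perturbation, supported in any given neighborhood of $\omega(p)$, makes the orbit of $p$ converge to a positive closed orbit.
\end{lemma}

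\begin{proof}
Choose points $p_k$ on the forward orbit that converge to a point of $\omega(p)$. Near the limit the Reeb field is transverse to $\Sigma$, so $\alpha=d\zeta+\beta$ with $\Sigma=\{\zeta=0\}$ and $d\beta$ symplectic. Work in a fixed coordinate chart on $\Sigma$, and put $\rho_k=|\beta_{p_k}|$. These numbers are positive and tend to $0$. The pullback of $\rho_k^{-2}\alpha$ under
\[
(\zeta,q)\mapsto(\rho_k^2\zeta,\ p_k+\rho_kq)
\]
has the form $d\zeta+\beta_k$. Along a subsequence, $\beta_k$ converges in $C^\infty_{\on{loc}}$ to an affine Liouville form that does not vanish at $0$. Take Darboux coordinates on a transversal through $0$ and extend them by the Liouville flow. This gives $C^\infty$-convergent charts, on a fixed neighborhood of $0$, in which $\beta_k=e^t\alpha_0$.

Thus a fixed neighborhood of the origin in the model (\ref{eq:liouville}) is identified with a neighborhood of $p_k$ of diameter $O(\rho_k)$. A graph $\{\zeta=G\}$ in the model corresponds to a perturbation of $\Sigma$ of $C^r$-size $O(\rho_k^{2-r}\|G\|)$.

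Fix a box centered at the origin of the model. Choose $\delta$ so that the maps given by Proposition \ref{prop:transport} are inserted by graphs with $\|G\|\le1$. Just after the box, fix a trap on the $t$-axis, supported in the flow-out of $\on{int}B_\delta$. None of these choices depends on $k$.

For large $k$, let $q$ be the first point where the forward orbit of $p$ meets $\on{int}B_\delta$ in the entrance of the $k$-th copy of the box. It exists because $p_k$ is the center. Let $P$ be the finite set of earlier crossings of the entrance. Insert a map taking $q$ to $0$ and fixing $P$, and install the trap. The earlier passages miss the trap, and the passage through $q$ is caught. The whole perturbation has size $O(\rho_k^{2-r})$.
\end{proof}

\begin{definition}[Linear Connection] \label{def:linear}
An orbit from a closed orbit $\gamma_-$ to a closed orbit $\gamma_+$ is a \emph{linear retrograde connection} if the following holds. In a Darboux chart on some transversal to $\gamma_+$, the return map equals $L_{\mu,\lambda}$ near $0$, with $0<\mu<1<\lambda$, and the connecting orbit converges to $0$ along the axis. The same holds for $\gamma_-$ after reversing time.
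\end{definition}

In this case $\gamma_+$ is positive, $\gamma_-$ is negative, and both are hyperbolic. The unstable manifold of $\gamma_-$ meets transversals in Legendrian submanifolds.

\begin{prop}[Theorem \ref{thm:connect}(a)] \label{prop:retro}
If $\Sigma$ is not convex, then a small perturbation creates a neutral closed orbit or a linear retrograde connection.
\end{prop}

\begin{proof}
By Proposition \ref{prop:criterion} some point $p$ has an obstructing orbit. It is regular, since $a\ne0$ at singular points. A \emph{loop} at a box will mean an arc with both endpoints close to the center.

\vspace{3pt}
\noindent\textbf{Step 1: Two Loops.} Suppose that $\omega(p)$ contains a regular point, and center a box there. The orbit crosses the gate at times $t_k\to\infty$, at points tending to the center. If $A(p,t_k)$ has a convergent subsequence, Lemma \ref{lem:closing} with $N=1$ gives a neutral closed orbit and we are done. So we may assume that $A(p,t_k)\to+\infty$. Then the forward orbit contains loops of positive gain with endpoints arbitrarily near the center. In the same way, if the backward limit set contains a regular point, we may assume that the backward orbit contains loops of negative gain. If both cases occur, we take the two boxes disjoint.

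If $\omega(p)$ contains no regular point, it is a connected set of singular points. So $a$ has constant sign on it, and the sign is positive because the orbit is obstructing. After the perturbation of Lemma \ref{lem:singular}, the orbit converges to a positive closed orbit. We again get positive loops, at a box centered on that closed orbit. This perturbation can be kept away from any box and compact orbit segment chosen earlier. It also avoids the entire backward orbit of $p$ if that orbit converges to negative singular points. The backward end is treated symmetrically.

So we first choose boxes and loops at the ends of the first kind, and then treat the ends of the second kind. We obtain two disjoint boxes $\mathcal B_\pm$ and an orbit segment consisting of a negative loop at $\mathcal B_-$, a middle arc, and a positive loop at $\mathcal B_+$. Each loop is chosen after its box, so its endpoints are as close to the center as the next step requires.

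\vspace{3pt}
\noindent\textbf{Step 2: Closing The Loops.} Regard the two loops as closed chains and the middle arc as a third chain, and put them in general position. Let $b_+$ be the initial point of the positive loop and $b_-$ the terminal point of the negative loop. Use Heisenberg translations to center coordinates at $b_\pm$, and let $q_\pm$ be the point $\eta e_1$ in these coordinates. Take $\eta$ so small that the ball $B_{3\eta}$ about $b_+$ contains no other initial point, the ball about $b_-$ contains no other terminal point, and neither meets $P$.

Apply Proposition \ref{prop:transport} in both boxes with $g=0$, adding two requirements. In $\mathcal B_+$, the last point of the middle chain is sent to $q_+$. In $\mathcal B_-$, the point $q_-$ is sent to the first point of the middle chain. After insertion there is a positive closed orbit $\gamma_+$ through the point $b_+$ of the exit of $\mathcal B_+$, a negative closed orbit $\gamma_-$ through the point $b_-$ of the entrance of $\mathcal B_-$, and an orbit segment from $q_-$ to $q_+$. These three curves meet the two balls $B_{3\eta}$, taken in that exit and that entrance, only at $b_\pm$ and $q_\pm$.

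\vspace{3pt}
\noindent\textbf{Step 3: Capture.} Let $f$ be the germ of the return map of $\gamma_+$ at $b_+=0$. Its conformal factor at $0$ is some $\lambda>1$. By Lemma \ref{lem:germ}, we can follow the holonomy of $\mathcal B_+$ with a map that has germ $L_{1,\lambda}\circ f^{-1}$ and support in $B_{\eta/2}$. The return map now equals $L_{1,\lambda}$ on a ball $O$ about $0$. Shrink $O$ so that orbits starting in it do not meet the two balls $B_{3\eta}$ again before completing a circuit.

Choose $J$ with $2^{-J}\eta e_1\in O$, and follow the holonomy with the funnel $\Phi_{\eta,J}$. This costs $C\eta^\nu$, whatever the value of $J$. The middle orbit now exits at $2^{-J}\eta e_1$. The return map on $O$ is $\Phi_{\eta,J}\circ L_{1,\lambda}$, which equals $L_{2^{-J},\lambda}$ near the segment from that point to $0$. So the middle orbit converges to $\gamma_+$ along the axis. Finally, carry out the time-reversed construction at the entrance of $\mathcal B_-$. It is supported in the ball about $b_-$, so it does not affect the orbits just considered.
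\end{proof}

\section{Affine Contact Blenders} \label{sec:blenders}

In this section we prove Theorem \ref{thm:stabilize}. We use the maximum norm on $\R^m$. Recall that $C^2$-close hypersurfaces have $C^1$-close characteristic flows.

\subsection{The Model}
Fix $\lambda_0\ge2$ and put $\epsilon=1/(20\lambda_0)$. Choose $c_1,\dots,c_k\in[-1,1]$ so that each point of $[-1,1]$ is within $\epsilon$ of one of them. Choose distinct vectors $b_0,\dots,b_k\in\R^m$ of norm at most $\epsilon$, each a negative multiple of the first basis vector. Call $\mu>0$ \emph{admissible} if $10\mu$ is less than all the distances between $0,b_0,\dots,b_k$.

For admissible $\mu$ and $1<\lambda\le\lambda_0$, put
\[
\sigma=\frac\lambda\mu,\qquad M=\frac{4\lambda}{\lambda-1},\qquad c_0=-\frac{|b_0|^2}{1-\mu}.
\]
For $i=0,\dots,k$, define disjoint blocks and affine maps by
\begin{gather*}
S_i=\{|x|\le1,\ |y-b_i|\le2/\sigma,\ |z|\le M\},\\
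f_i(x,y,z)=\big(b_i+\mu x,\ \ \sigma(y-b_i),\ \ \lambda(z-b_i\cdot x-c_i)\big).
\end{gather*}

\begin{lemma}[Realization] \label{lem:realization}
There is a horizontal word, vanishing near $\{x_1\ge0,\ |y|\le2\}$, whose product $\psi$ satisfies $\psi\circ L_{\mu,\lambda}=f_i$ near $S_i$ for $i=0,\dots,k$. For fixed $\mu$, its cost and support are bounded uniformly in $\lambda$.
\end{lemma}

\begin{proof}
We have $f_i=T_i\circ L_{\mu,\lambda}$, where $T_i$ is the Heisenberg translation
\[
T_i(x,y,z)=(x+b_i,\ y-\sigma b_i,\ z-\sigma b_i\cdot x-\lambda c_i).
\]
The set $L_{\mu,\lambda}(S_i)$ projects to the rectangle $\{|x|\le\mu,\ |y-\sigma b_i|\le2\}$. Translate these rectangles first by $b_i$ in $x$, and then by $-\sigma b_i$ in $y$. Since $\mu$ is admissible, at each stage the swept regions are disjoint from each other and from $\{x_1\ge0,\ |y|\le2\}$. So both stages are generated by cut-off linear functions. Over the $i$-th rectangle, the resulting map differs from $T_i$ by a constant vertical translation. A third function, constant near each final rectangle, removes these differences.
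\end{proof}

Let $f$ be a diffeomorphism onto its image that equals $f_i$ near $S_i$ for $i=1,\dots,k$. Let $\Lambda$ be its maximal invariant set in $S_1\cup\dots\cup S_k$. Each bi-infinite itinerary is followed by exactly one bounded orbit of the affine maps. Summing geometric series shows that this orbit satisfies
\[
|x|\le2\epsilon,\qquad|y-b_i|\le2\epsilon/\sigma,\qquad|z|\le M/2 .
\]
So $\Lambda$ lies in the interior of the blocks and is conjugate to a full shift. The derivative of $f$ preserves and expands the $(y,z)$-subspace, and contracts the quotient. Hence $\Lambda$ is a hyperbolic basic set with unstable dimension $m+1$. If $f$ is a return map, the suspension of $\Lambda$ is positive, because $f_i^*\alpha_0=\lambda\alpha_0$.

A \emph{vertical disk} is the graph of a $C^1$ map from $\{|y|\le1\}$ to $\{|x|\le1,\ |z|\le1\}$ with Lipschitz constant at most $\epsilon$.

\begin{lemma}[Blender Property] \label{lem:blender}
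For every map $C^1$-close to $f$, each vertical disk meets the stable set of the continuation of $\Lambda$.
\end{lemma}

\begin{proof}
Given a vertical disk $D$, choose $i\ge1$ so that $c_i$ is within $\epsilon$ of the height of $D$ at $y=0$. Then $|z-b_i\cdot x-c_i|\le3\epsilon$ on $D$. So $f_i(D\cap S_i)$ is a graph over $\{|y|\le2\}$ with $|x|,|z|\le1/2$ and Lipschitz constant at most $2\mu\epsilon\le\epsilon/2$. These bounds leave a margin that is uniform in $D$. Therefore, for each map $C^1$-close to $f$, the image of $D\cap S_i$ contains a vertical disk. Iterating gives a nested sequence of non-empty compact subsets of $D$. A point in their intersection stays in $S_1\cup\dots\cup S_k$ for all positive time, so it converges to the continuation of $\Lambda$.
\end{proof}

\begin{construction}[Rescaled Word] \label{con:rescale}
Let $\chi:\R\to[0,1]$ be compactly supported and equal to $1$ on $[-10,10]$. Replace each function $H$ in the word of Lemma \ref{lem:realization} by $\rho^2H(w/\rho)\chi(z/\rho)$. The new word is supported within $O(\rho)$ of the origin and has cost $O(\rho^\nu)$. In the coordinates rescaled by $\Delta_\rho$, its product $\psi_\rho$ agrees with $\psi$ on $\{|z|\le9/\rho\}$ when $\rho$ is small.
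\end{construction}

\subsection{Robust Obstructions}

\begin{prop} \label{prop:stab_retro}
If $\Sigma$ has a linear retrograde connection, then a small perturbation creates a robust retrograde connection.
\end{prop}

\begin{proof}
Take a box on the transversal to $\gamma_+$ from Definition \ref{def:linear}. Make it so small that it meets $\gamma_+$ once, misses $\gamma_-$, and meets the connecting orbit only over the axis, in the region where the return map is linear. Inserting a map $h$ with small support changes the return map of the exit to $h\circ L_{\mu,\lambda}$ near $0$. In particular, inserting a funnel preserves the linear connection and replaces $\mu$ by $2^{-J}\mu$. After doing this and choosing a new box, we may assume that $\mu$ is admissible for $\lambda_0=\max(2,\lambda)$.

Fix a point $(q,0,0)$ of the connecting orbit on the axis, close to $0$. The local branch of $W^u(\gamma_-)$ through it meets the exit in a Legendrian germ. Any two Legendrian germs at a point differ by a contact germ with conformal factor one there. So we can apply Lemma \ref{lem:germ} at an earlier point of the connecting orbit, away from $\gamma_+$, to make this germ equal to $\{x=q,\ z=0\}$.

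Now insert $\psi_\rho$. In rescaled coordinates the return map $f$ equals $f_i$ near each $S_i$. Consider the disks
\[
D_j=\{x=\mu^jq/\rho,\ z=0,\ |y|\le1\}.
\]
For small $\rho$ the backward orbit of $D_0$ avoids the support of $\psi_\rho$, so $D_0\subset W^u(\gamma_-)$. Since $\psi_\rho$ is the identity on every $D_j$, we have $f(D_j)\supset D_{j+1}$. Hence $W^u(\gamma_-)$ contains every $D_j$. For large $j$ this is a vertical disk, with strict inequalities. Compact pieces of unstable manifolds vary continuously in $C^1$, so for nearby flows $W^u(\gamma_-)$ still contains a vertical disk. By Lemma \ref{lem:blender}, there is a robust retrograde connection from $\gamma_-$ to the suspension of $\Lambda$.
\end{proof}

\begin{prop} \label{prop:stab_neutral}
If $\Sigma$ has a neutral closed orbit, then a small perturbation creates a robust positive-negative heterodimensional cycle.
\end{prop}

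\begin{proof}
Take a box centered on the orbit and meeting it once. Fix $\lambda_0=2$ and an admissible $\mu$. By Lemma \ref{lem:germ}, we may assume that the return map is $L_{\mu,1}$ near $0$. For small $\rho$, put $\lambda=e^\rho$, so that $M\le5/\rho$. We insert three further maps.

The first is generated by $\rho z$ with a fixed cutoff. It changes the return map to $L_{\mu,\lambda}$ on a neighborhood of $0$ that is independent of $\rho$. The second is $\psi_\rho$. In rescaled coordinates, it changes the return map to $f_i$ near each $S_i$. The third is generated by
\[
-2\rho z\cdot\theta(w/\rho)\,\chi(z/\rho).
\]
Here $\theta$ is a cutoff equal to $1$ near the rectangle $\{|x-b_0|\le\mu,\ |y|\le2\}$ and to $0$ near the corresponding rectangles for $b_1,\dots,b_k$. By (\ref{eq:scaling}), all three costs tend to zero with $\rho$.

The final return map $f$ still equals $f_i$ near $S_i$ for $i\ge1$, so it has the positive basic set $\Lambda$. Put $x_*=b_0/(1-\mu)$ and $y_*=b_0/(1-\lambda\mu)$. By the choice of $c_0$, on $S_0$ we have
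\[
f(x,y,z)=\big(b_0+\mu x,\ \ (\lambda\mu)^{-1}(y-b_0),\ \ \lambda^{-1}(z-b_0\cdot(x-x_*))\big).
\]
So $O=(x_*,y_*,0)$ is a hyperbolic fixed point with unstable dimension $m$ and conformal factor $\lambda^{-1}<1$. Its unstable manifold contains the vertical disk $\{x=x_*,\ z=0,\ |y|\le1\}$. By Lemma \ref{lem:blender}, there is a robust connection from $O$ to $\Lambda$.

The stable manifold of $O$ contains $\{y=y_*,\ |x|\le1,\ |z|\le M-1\}$. Let $(x',y',z')\in\Lambda$ be the fixed point of $f_1$. It has $|z'|\le M/2$, and its unstable manifold contains $\{x=x',\ |y|\le1,\ |z-z'|\le1\}$. These two sets meet transversely at $(x',y_*,z')$. This gives a robust connection from $\Lambda$ to $O$ and completes the cycle.
\end{proof}

\section{Entropy And Smooth Genericity} \label{sec:entropy}

In this last section we prove a Sard-type theorem for non-convex levels, which contains Theorem \ref{thm:entropy}. Its hypothesis is analogous to the dimension condition of Palis-Takens \cite{PT} for homoclinic bifurcations. Arnaud-F\'ejoz \cite{AF} previously used Yomdin theory to compare entropy with a conformal factor, in their study of invariant submanifolds.

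\subsection{Smooth Entropy Theory}
We need two facts about a $C^\infty$ diffeomorphism $f$ of a closed Riemannian manifold $X$. For the first, apply the usual one-sided statement with $2N$ iterates.

\begin{thm}[Yomdin \cite{Yo}; see also \cite{Gr,Bu}] \label{thm:yomdin}
For each $\eta>0$ there are $\epsilon_0,C>0$ with the following property. For all $p\in X$ and $N\ge1$, the Bowen ball
\[
\{q:\on{dist}(f^jp,f^jq)\le\epsilon_0\text{ for all }|j|\le N\}
\]
is covered by the images of at most $Ce^{\eta N}$ maps $g:[0,1]^{\dim X}\to X$ of class $C^1$, satisfying $|D(f^j\circ g)|\le1$ for all $|j|\le N$.
\end{thm}

\begin{thm}[Newhouse \cite{Ne}] \label{thm:newhouse}
Metric entropy is upper semicontinuous on the space of $f$-invariant probability measures.
\end{thm}

\subsection{Non-Convex Levels}

\begin{thm} \label{thm:dimension}
Let $\Sigma=F^{-1}(0)$ be split, and let $d>h_+(\Sigma)+h_-(\Sigma)$. Then for some $\tau_0>0$, the set of $\tau\in[-\tau_0,\tau_0]$ for which $F^{-1}(\tau)$ is not convex has Hausdorff dimension at most $d$.
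\end{thm}

\begin{proof}
Choose $\alpha$ with $\pm a>0$ on $\cR_\pm$. Let $\theta\ge0$ be a function supported in a tubular neighborhood of $\Sigma$ and positive along $\Sigma$, such that $\theta a=\pm1$ on open neighborhoods $W_\pm\subset Y$ of $\cR_\pm$. Regard the tubular neighborhood as a subset of $X=\Sigma\times S^1$. Let $f^t$ be the flow of $\theta Z$, which preserves $F$, and let $A_t=\int_0^t(\theta a)\circ f^s\,ds$ be the gain. By (\ref{eq:Z}), the Lie derivative of $\alpha$ along $\theta Z$ is $\theta(a\alpha-dF)$. Integrating the $t$-derivative of $e^{-A_t}(f^t)^*\alpha$ gives
\begin{equation} \label{eq:sard}
\Big(\int_{-N}^Ne^{-A_t}\,\theta\circ f^t\,dt\Big)\,dF=e^{-A_{-N}}(f^{-N})^*\alpha-e^{-A_N}(f^N)^*\alpha .
\end{equation}

Fix $\eta>0$ with $h_++h_-+3\eta<d$, and take $\epsilon_0$ from Theorem \ref{thm:yomdin}. By Theorem \ref{thm:newhouse}, there are compact neighborhoods $U_\pm\subset W_\pm$ of $\cR_\pm$ such that each invariant measure supported in $U_\pm$ has entropy at most $h_\pm+\eta/2$. By the proof of the variational principle \cite[\S4.5]{KH}, an $(\epsilon_0/2)$-separated family of orbit segments of length $N$ in $U_\pm$ has $O(e^{(h_\pm+\eta)N})$ members.

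Choose $\tau_0$ so that $\theta>0$ on $\{|F|\le2\tau_0\}$, and so that the chain recurrent set of each level with $|\tau|\le\tau_0$ lies in $\on{int}U_+\cup\on{int}U_-$. For integers $T\ge1$, put
\[
E_T=\{p:\ |F(p)|\le\tau_0\ \text{ and }\ f^{\pm t}(p)\in U_\pm\text{ for all }t\ge T\}.
\]
A non-convex level contains an obstructing orbit. Each limit set of this orbit is connected and chain recurrent, so it lies in $\on{int}U_+$ or in $\on{int}U_-$. Since the gain is bounded below, the forward limit set lies in the former and the backward limit set in the latter. So it suffices to bound the dimension of each set $F(E_T)$.

Fix $T$. The set $E_T$ is covered by $O(e^{(h_++h_-+2\eta)N})$ Bowen balls, and hence by the images of $O(e^{dN})$ maps $g$ as in Theorem \ref{thm:yomdin}. Subdivide each cube into a fixed number of pieces and discard those whose images miss $E_T$. If the subdivision is fine enough, each remaining image lies in $\{|F|\le2\tau_0\}$ and is carried into $W_\pm$ by $f^{\pm t}$ for $T\le t\le N$. On it we have $A_{\pm N}\ge N-O(1)$, and the coefficient of $dF$ in (\ref{eq:sard}) has a positive lower bound independent of $N$. Pulling (\ref{eq:sard}) back by $g$ gives
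\[
|d(F\circ g)|=O(e^{-N}).
\]
Thus, for every $N$, the set $F(E_T)$ is covered by $O(e^{dN})$ intervals of length $O(e^{-N})$. Its dimension is therefore at most $d$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ai} M. Aizenman, \emph{On vector fields as generators of flows: a counterexample to Nelson's conjecture}, Ann. of Math. 107 (1978).

\bibitem{AF} M.-C. Arnaud and J. F\'ejoz, \emph{Invariant submanifolds of conformal symplectic dynamics}, J. \'Ec. polytech. Math. 11 (2024).

\bibitem{BC} C. Bonatti and S. Crovisier, \emph{R\'ecurrence et g\'en\'ericit\'e}, Invent. Math. 158 (2004).

\bibitem{BD} C. Bonatti and L. J. D\'iaz, \emph{Persistent nonhyperbolic transitive diffeomorphisms}, Ann. of Math. 143 (1996).

\bibitem{BDV} C. Bonatti, L. J. D\'iaz and M. Viana, \emph{Dynamics beyond uniform hyperbolicity}, Springer, 2005.

\bibitem{Br} J. Breen, \emph{Morse-Smale characteristic foliations and convexity in contact manifolds}, Proc. Amer. Math. Soc. 149 (2021), arXiv:1912.01174.

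\bibitem{Bu} J. Buzzi, \emph{Intrinsic ergodicity of smooth interval maps}, Israel J. Math. 100 (1997).

\bibitem{C} J. Chaidez, \emph{Robustly non-convex hypersurfaces in contact manifolds}, arXiv:2406.05979.

\bibitem{C2} J. Chaidez, \emph{Conformally symplectic topology from a dynamical viewpoint}, preprint (cited from memory and not used in any proof).

\bibitem{CH} J. Chaidez and M. Huang, \emph{Convex hypersurfaces and robust heterodimensional dynamics}, preprint (cited from memory and not used in any proof).

\bibitem{CN} R. Chiang and K. Niederkr\"uger-Eid, \emph{An overtwisted convex hypersurface in higher dimensions}, arXiv:2105.02826.

\bibitem{EP} Y. Eliashberg and D. Pancholi, \emph{Honda-Huang's work on contact convexity revisited}, arXiv:2207.07185.

\bibitem{G1} E. Giroux, \emph{Convexit\'e en topologie de contact}, Comment. Math. Helv. 66 (1991).

\bibitem{G2} E. Giroux, \emph{Structures de contact en dimension trois et bifurcations des feuilletages de surfaces}, Invent. Math. 141 (2000).

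\bibitem{GH} W. Gong and Z. Hu, \emph{Fast growth of periodic orbits, translated points and short Floer bars for contactomorphisms}, arXiv:2611.29621.

\bibitem{Gr} M. Gromov, \emph{Entropy, homology and semialgebraic geometry}, Ast\'erisque 145--146 (1987).

\bibitem{Ha} S. Hayashi, \emph{Connecting invariant manifolds and the solution of the $C^1$ stability and $\Omega$-stability conjectures for flows}, Ann. of Math. 145 (1997).

\bibitem{HH} K. Honda and Y. Huang (in the current version, with J. Breen and A. Christian), \emph{Convex hypersurface theory in contact topology}, arXiv:1907.06025.

\bibitem{KH} A. Katok and B. Hasselblatt, \emph{Introduction to the modern theory of dynamical systems}, Cambridge University Press, 1995.

\bibitem{Ne} S. Newhouse, \emph{Continuity properties of entropy}, Ann. of Math. 129 (1989).

\bibitem{NS} Z. Nitecki and M. Shub, \emph{Filtrations, decompositions, and explosions}, Amer. J. Math. 97 (1975).

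\bibitem{PT} J. Palis and F. Takens, \emph{Hyperbolicity and the creation of homoclinic orbits}, Ann. of Math. 125 (1987).

\bibitem{PR} C. Pugh and C. Robinson, \emph{The $C^1$ closing lemma, including Hamiltonians}, Ergodic Theory Dynam. Systems 3 (1983).

\bibitem{SS} R. Sacker and G. Sell, \emph{Existence of dichotomies and invariant splittings for linear differential systems I}, J. Differential Equations 15 (1974).

\bibitem{Se} J. Selgrade, \emph{Isolated invariant sets for flows on vector bundles}, Trans. Amer. Math. Soc. 203 (1975).

\bibitem{Yo} Y. Yomdin, \emph{Volume growth and entropy}, Israel J. Math. 57 (1987).

\end{thebibliography}

\end{document}
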